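\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\varepsilon}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}

\title{Isometric Rigidity of Finite Energy Spaces in big classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\te$ represent a big cohomology class on a compact K\"ahler manifold $X$, and let $p\geq1$. We show that an arbitrarily small ball in the metric space $(\E^p(X,\te),d_p)$ determines $p$, the manifold $X$ and the positive part of the class, up to bimeromorphic equivalence and complex conjugation. Every isometry between connected open subsets of two such spaces is induced by a bimeromorphic or anti-bimeromorphic map, apart from one explicit involution when $p=2$. No differentiability is assumed. In particular, we compute all the isometry groups, and we show that the distance on the space of K\"ahler potentials determines the complex manifold and its K\"ahler class up to conjugation.
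\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The space $\cH_\om$ of K\"ahler potentials on a compact K\"ahler manifold $(X,\om)$ is formally a symmetric space of noncompact type \cite{Mab87,Sem92,Don99}. Chen \cite{Che00} proved that its length metric $d_2$ is a distance. Darvas \cite{Dar17,Dar15} introduced the distances $d_p$ for $p\geq 1$ and identified the completions with the finite energy spaces $\E^p(X,\om)$. The construction was carried over to big classes for $p=1$ in \cite{DDL18a}, to big and nef classes in \cite{DNL20}, and to all big classes and all $p$ by Gupta \cite{Gup24a}.

The resulting spaces look much alike. They satisfy the same convexity inequalities with the same constants \cite{DL20,Gup24a,Gup24b}, and the completed tangent space at a smooth potential is always isometric to $L^p(0,1)$. So one would like to know what the metric space remembers about $X$, and what its symmetries are. For Teichm\"uller space the corresponding question is answered by Royden's theorem \cite{Roy71}.

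Earlier work concerns K\"ahler classes and $p=2$. Lempert \cite{Lem19} determined the differentials of smooth local isometries of $\cH_\om$. Using this, Darvas \cite{Dar21} proved that every \emph{differentiable} global isometry of $\cH_\om$ comes from a holomorphic or antiholomorphic automorphism, possibly composed with an involution that he calls the Monge--Amp\`ere flip. He also showed that $\E^2(X,\om)$ has no local symmetries. This classification starts from the differential. An isometry of the completion, however, has no evident reason to send any smooth potential to a smooth one, and a big class may have no smooth potentials at all.

In this paper we classify the isometries for all $p$ and all big classes, locally as well as globally, with no regularity assumption.

Throughout, $X$ and $Y$ are connected compact K\"ahler manifolds of positive, possibly different, dimensions. They carry smooth closed real $(1,1)$-forms $\te$ and $\eta$ representing big classes $\alpha$ and $\beta$. We normalize Monge--Amp\`ere measures to have mass one, and we normalize $d_p$ and the Monge--Amp\`ere energy $I$ accordingly. If $\bar X$ is the conjugate manifold, then $\E^p(\bar X,-\te)=\E^p(X,\te)$. We write $\gamma=\langle\gamma\rangle+\{N(\gamma)\}$ for Boucksom's divisorial Zariski decomposition of a big class \cite{Bou04}.

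\begin{mydef}\label{def:equiv}
An \emph{equivalence} from $(Y,\beta)$ to $(X,\alpha)$ is a bimeromorphic map $f:Y\dashrightarrow X$ such that $\langle\pi^*\alpha\rangle=\langle\pi'^*\beta\rangle$ on a K\"ahler resolution $X\xleftarrow{\pi}Z\xrightarrow{\pi'}Y$ of its graph.
\end{mydef}

An equivalence comes with a function $h$, unique up to an additive constant, that solves
\begin{equation}\label{eq:h}
\pi^*\te-[N(\pi^*\alpha)]=\pi'^*\eta-[N(\pi'^*\beta)]+dd^ch .
\end{equation}
We regard $h$ as a function on a Zariski open subset of $Y$.

\begin{thm}\label{thm:main}
Let $1\leq p,q<\infty$, let $U\subset\E^p(X,\te)$ be nonempty, open and connected, and let $F$ be a distance preserving map from $U$ onto an open subset of $\E^q(Y,\eta)$. Then $p=q$, and there is an equivalence $f$ from $(Y,\beta)$ to $(X,\alpha)$ or to $(\bar X,-\alpha)$, with a solution $h$ of \eqref{eq:h}, such that one of the following holds:
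\begin{enumerate}
\item $F(u)=u\circ f+h$ for all $u\in U$;
\item $p=2$ and $F(u)=u\circ f+h-2I(u)$ for all $u\in U$.
\end{enumerate}
Conversely, each of these formulas defines an isometry of $\E^p(X,\te)$ onto $\E^p(Y,\eta)$.
\end{thm}

Replacing $\te$ by $a\te$ multiplies distances by $a$, so the theorem also classifies homotheties, and the normalization of $d_p$ plays no role. The image has to be open, since pulling back by a projection $X\times X'\to X$ gives an isometric embedding. It also matters that $U$ is open for $d_p$. The complex Legendre transforms of \cite{BCKR20} are Riemannian isometries between $C^\infty$-open subsets of $\cH_\om$, and they are not of the above form.

\subsection{Consequences}
Let $\mathrm{Bim}^\pm(X,\alpha)$ be the group of equivalences from $(X,\alpha)$ to itself or to its conjugate.

\begin{cor}\label{cor:group}
The isometry group of $(\E^p(X,\te),d_p)$ is isomorphic to $\mathrm{Bim}^\pm(X,\alpha)\times\R$ if $p\neq2$, and to $\mathrm{Bim}^\pm(X,\alpha)\times\mathrm{Isom}(\R)$ if $p=2$.
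\end{cor}

\begin{cor}\label{cor:torelli}
Let $p\geq1$.
\begin{enumerate}
\item If $\te$ and $\eta$ are K\"ahler forms, then the map $f$ in Theorem~\ref{thm:main} is biholomorphic with $f^*\alpha=\beta$, or anti-biholomorphic with $f^*\alpha=-\beta$, and $h$ is smooth. In particular, every $d_p$-preserving bijection between two spaces of smooth K\"ahler potentials is smooth, and is given by Theorem~\ref{thm:main}.
\item Let $X,Y$ be projective of general type, with $\alpha=c_1(K_X)$ and $\beta=c_1(K_Y)$. Then $\E^p(X,\te)$ and $\E^p(Y,\eta)$ contain isometric nonempty open sets if and only if $Y$ is birational to $X$ or to $\bar X$.
\item The space $\E^p(X,\te)$ is isometric to the finite energy space of some big and nef class if and only if $\langle\pi^*\alpha\rangle$ is nef for some K\"ahler modification $\pi:Z\to X$.
\end{enumerate}
\end{cor}

Part (1) is a Myers--Steenrod theorem for $\cH_\om$. To our knowledge it is new for every $p$, already on Riemann surfaces. Part (2) may be compared with the birational Torelli theorem for pluricanonical pseudonorms of Chi and Yau \cite{CY08}. Nakayama constructed big classes for which the condition in (3) fails \cite[Chapter IV]{Nak04}. Hence some of the spaces of \cite{Gup24a} are not isometric to any of the spaces of \cite{DNL20}.

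We deduce Theorem~\ref{thm:main} from a statement about the symmetries of the geodesic equation. Call a map defined on a ball \emph{affine} if it sends weak geodesic segments to weak geodesic segments, respecting the parametrization.

\begin{thm}\label{thm:affine}
Let $U\subset\E^p(X,\te)$ be nonempty, open and connected, and let $F$ be a locally affine bi-Lipschitz map from $U$ onto an open subset of $\E^q(Y,\eta)$. Then $p=q$ and
\begin{equation}\label{eq:standard}
F(u)=a\,u\circ f+h+(b-a)I(u),
\end{equation}
where $a>0$, $b\neq0$, and $f$ is an equivalence from $(Y,\beta)$ to $(X,a\alpha)$ or to $(\bar X,-a\alpha)$, with associated function $h$.
\end{thm}

\subsection{Strategy of the proof}
A pair of potentials has a \emph{spectrum} $\la(u,v)$, a nonincreasing function on $(0,1)$. It is the counterpart of the vector valued distance in a symmetric space, and it encodes every $d_p$ as well as the pointwise order. In the K\"ahler case it is the rearranged form of Berndtsson's measure \cite{Ber18}. The proof has three steps.

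First we show that isometries are locally affine. For $p>1$ this follows from the uniqueness of geodesics. For $p=1$ geodesics are not unique, and we single out the weak ones by convexity of the distance, in the spirit of \cite{DeL15}. The test potentials have deep, thin wells.

Next we show that for an affine map, $\la(Fu,Fv)$ depends only on $\la(u,v)$. In finite dimensions, affine images of a Riemannian manifold are governed by holonomy invariant norms \cite{Lyt12}. On $\cH_\om$, Lempert \cite{Lem22} related holonomy invariance to rearrangement invariance. We adapt these two ideas to big classes, using a dense set of potentials that are K\"ahler on the ample locus. What makes this work is that we differentiate $\la(Fu,Fv)$ and never $F$, so nothing needs to be known about the regularity of $F(u)$. An argument with majorization then shows that a bi-Lipschitz $F$ preserves the spectrum, after a normalization.

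Finally, a map that preserves the spectrum preserves maxima. We recover the points of $X$ from this operation, as in Kaplansky's theorem on lattices of continuous functions \cite{Kap47}. Potentials with finite energy poles allow us to do so inside a small ball.

\subsection{Organization}
Section~\ref{sec:prelim} collects known results and introduces the spectrum. Section~\ref{sec:K} studies potentials that are K\"ahler on the ample locus. The three steps above occupy Sections~\ref{sec:geod}, \ref{sec:hol} and \ref{sec:points}. Section~\ref{sec:proofs} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Finite energy spaces}
We refer to \cite{BEGZ10} for pluripotential theory in big classes. Let $n=\dim X$, let $\om$ be a K\"ahler form, and write $dd^c=i\partial\bar\partial$, $\te_u=\te+dd^cu$ and $\mu_u=\te_u^n/\Vol(\te)$. Let $\E^\infty$ be the set of $\te$-psh functions with minimal singularities. By $\sup(v-u)$ we mean the least $c\leq\infty$ with $v\leq u+c$. An inequality between $\te$-psh functions that holds almost everywhere holds everywhere.

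The ample locus $\Omega$ of $\alpha$ is a connected Zariski open set. By \cite{Bou04} there is a $\te$-psh function $\rho$ with $\te_\rho\geq\ee\om$ for some $\ee>0$, which is smooth on $\Omega$ and equals $-\infty$ off $\Omega$. Replacing $\rho$ by $(1+\delta)\rho$ for small $\delta>0$, we may assume that for every $u\in\E^\infty$, the function $\rho-u$ tends to $-\infty$ at $X\setminus\Omega$.

Let $P(\varphi)$ be the largest $\te$-psh function below $\varphi$, let $P(u,v)=P(\min(u,v))$, and put $\cH_\te=\{P(\varphi):\varphi\in C^\infty(X)\}$. Every $\te$-psh function is a decreasing limit of elements of $\cH_\te$. These elements are continuous on $\Omega$. Indeed, normalize $\rho\leq P(\varphi)$. Demailly's regularization \cite{Dem92} of $(1-\delta)P(\varphi)+\delta\rho$ and Hartogs' lemma give a function between this potential and $P(\varphi)+\delta$ that is continuous on $\Omega$.

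The weak geodesic $u_t$ joining $u_0,u_1\in\E^p$ is the upper envelope of the subgeodesics whose boundary values lie below $u_0,u_1$. It is convex in $t$ and monotone in the endpoints. It remains a weak geodesic if we restrict it to a subinterval or add an affine function of $t$. If $u_0,u_1\in\E^\infty$ and $c\geq\|u_0-u_1\|_\infty$, then $u_t$ is $c$-Lipschitz in $t$, and Legendre inversion of \cite[Lemma 2.6]{Gup24a} gives
\begin{equation}\label{eq:legendre}
u_t=\sup_{|\tau|\leq c}\big(P(u_0,u_1-\tau)+t\tau\big)\quad\text{on }\Omega.
\end{equation}
In this case we write $\ell(u_0,u_1)=\dot u_0$, a bounded function on $\Omega$. It is monotone in $u_1$.

\begin{thm}[\cite{Gup24a,DDL18a}]\label{thm:known}
Let $p\geq1$.
\begin{enumerate}
\item The space $(\E^p,d_p)$ is complete and stable under $P(\cdot,\cdot)$, and $d_p(u,v)^p$ is uniformly comparable to $\int|u-v|^p(\mu_u+\mu_v)$. A decreasing sequence with limit in $\E^p$ converges for $d_p$, and $d_p$-convergence implies $L^1$-convergence.
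\item Weak geodesics are constant speed $d_p$-geodesics, and for $p>1$ there are no others. The energy $I$ is affine along them.
\item If $u\in\cH_\te$ and $v\in\E^\infty$, then $d_p(u,v)^p=\int|\ell(u,v)|^p\mu_u$.
\item $d_1(u,v)=I(u)+I(v)-2I(P(u,v))$.
\end{enumerate}
\end{thm}

We also use the following standard facts \cite{BEGZ10,DDL18a,DDL18b}. The energy is continuous along monotone sequences in $\E^\infty$ that converge almost everywhere to an element of $\E^\infty$. For $u,v\in\E^\infty$,
\begin{gather}
I(v)-I(u)=\frac{1}{(n+1)\Vol(\te)}\sum_{j=0}^n\int(v-u)\,\te_u^j\wedge\te_v^{n-j}\leq\int(v-u)\mu_u,\label{eq:energy}\\
\mu_{P(u,v)}\leq\mathbf 1_{\{P(u,v)=u\}}\mu_u+\mathbf 1_{\{P(u,v)=v\}}\mu_v.\label{eq:rooftop}
\end{gather}

\subsection{The spectrum of a pair of potentials}
For K\"ahler classes, results close to those of this subsection appear in \cite{Ber18,DLR20,DL20,Lem22}. For $u,v\in\E^1$ put
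\[
D(u,v)=I(v)-I(P(u,v))=\tfrac12\big(d_1(u,v)+I(v)-I(u)\big)\geq 0.
\]
This function satisfies the triangle inequality and vanishes exactly when $v\leq u$. Hence it is nonincreasing in $u$ and nondecreasing in $v$. From \eqref{eq:energy} and \eqref{eq:rooftop} we get
\begin{equation}\label{eq:Dupper}
D(u,v)\leq\int(v-u)_+\,\mu_u\qquad(u,v\in\E^\infty).
\end{equation}
If $u_t,v_t$ are weak geodesics, then
\begin{equation}\label{eq:Dconvex}
D(u_s,u_t)=(t-s)D(u_0,u_1)\ \text{ for }s\leq t,\qquad t\mapsto D(u_t,v_t)\ \text{ is convex}.
\end{equation}
The first statement follows from Theorem~\ref{thm:known}(2). For the second, $P(u_t,v_t)$ lies above the weak geodesic joining $P(u_0,v_0)$ to $P(u_1,v_1)$, and likewise on subintervals, so $I(P(u_t,v_t))$ is concave.

Call $u\in\E^\infty$ \emph{regular} if $D(u+c,v)=\int(\ell(u,v)-c)_+\mu_u$ for all $v\in\E^\infty$ and $c\in\R$.

\begin{lem}\label{lem:regular}
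Elements of $\cH_\te$ are regular. If $u$ is regular and $v,w\in\E^\infty$, then $\int\ell(u,v)\mu_u=I(v)-I(u)$ and
\[
\int\big(\ell(u,w)-\ell(u,v)\big)_+\mu_u\leq D(v,w),
\]
with equality if $v-u$ or $w-u$ is constant.
\end{lem}

\begin{proof}
For $u\in\cH_\te$ we have $d_1(u+c,v)=\int|\ell(u,v)-c|\mu_u$. Taking $c\ll0$ gives the formula for $I(v)-I(u)$, and regularity follows. For any regular $u$, that formula is the case $c\ll0$ of the definition. Integrating
\[
\ell(u,P(v,w))\leq\min(\ell(u,v),\ell(u,w))
\]
now gives the inequality. The cases of equality follow from the definition and from $D(v,w)-D(w,v)=I(w)-I(v)$.
\end{proof}

Let $\W^p$ be the cone of nonincreasing functions in $L^p(0,1)$. For an integrable function $\xi$ on a probability space, let $\xi^*$ be its nonincreasing rearrangement, $\bar\xi$ its mean, and
\[
S_m(\xi)=\int_0^m\xi^*=\inf_{c\in\R}\Big(mc+\int(\xi-c)_+\Big),\qquad0\leq m\leq1.
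\]
We write $\xi\prec\zeta$ if $S_m(\xi)\leq S_m(\zeta)$ for all $m$, with equality at $m=1$. This is a partial order on $\W^p$. Recall that rearrangement is a contraction in $L^p$.

\begin{thm}\label{thm:spectrum}
For $u,v\in\E^p$ there is a unique $\la(u,v)\in\W^p$ such that $\int_0^1(\la(u,v)-c)_+=D(u+c,v)$ for all $c\in\R$. It has the following properties.
\begin{enumerate}
\item Its $L^p$ norm is $d_p(u,v)$, its mean is $I(v)-I(u)$, and its essential supremum is $\sup(v-u)$. Moreover $\la(u,v+c)=\la(u,v)+c$ and $\la(v,u)=(-\la(u,v))^*$.
\item $\|\la(u,v)-\la(u',v')\|_p\leq d_p(u,u')+d_p(v,v')$.
\item $\la(u,w)\prec\la(u,v)+\la(v,w)$.
\item Along weak geodesics, $\la(u_0,u_t)=t\la(u_0,u_1)$ and $\la(u_t,v_t)\prec(1-t)\la(u_0,v_0)+t\la(u_1,v_1)$.
\end{enumerate}
\end{thm}

\begin{proof}
The defining identity determines the distribution of $\la(u,v)$, which gives uniqueness. It also shows that $\la(u,v)\leq c$ if and only if $v\leq u+c$.

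For $u,v\in\cH_\te$ take $\la(u,v)=\ell(u,v)^*$. Then (1) follows from Lemma~\ref{lem:regular} and Theorem~\ref{thm:known}(3). Let $\nu_1$ be the Dirac mass at $0$, and let $\nu_p=p(p-1)c^{p-2}dc$ on $[0,\infty)$ for $p>1$. Since $\int(x-c)_+d\nu_p(c)=x_+^p$, property (1) implies
\begin{equation}\label{eq:dpD}
d_p(u,v)^p=\int\big(D(u+c,v)+D(v+c,u)\big)\,d\nu_p(c).
\end{equation}
For $u,v,w\in\cH_\te$, apply Lemma~\ref{lem:regular} to the pairs $(v+c,w)$ and $(w+c,v)$ and integrate against $\nu_p$. This gives $\|\ell(u,w)-\ell(u,v)\|_{L^p(\mu_u)}\leq d_p(v,w)$, and with the symmetry in (1) we obtain (2) on $\cH_\te$. So $\la$ extends continuously to $\E^p\times\E^p$. As $d_1\leq d_p$, the defining identity, (1), (2) and \eqref{eq:dpD} pass to the limit.

Finally, $S_m(\la(u,v))=\inf_c(mc+D(u+c,v))$. Thus (3) follows from the triangle inequality for $D$, and (4) follows from \eqref{eq:Dconvex} applied to geodesics shifted by affine functions of $t$.
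\end{proof}

We will use several consequences without further comment. By \eqref{eq:dpD} and \eqref{eq:Dconvex}, the function $d_p(u_t,v_t)^p$ is convex. So balls are convex for weak geodesics, and weak geodesics depend continuously on their endpoints. If $u\leq v\leq w$, then $d_p(u,v)$ and $d_p(v,w)$ are at most $d_p(u,w)$. By (1),
\begin{equation}\label{eq:interp}
d_p(u,v)\leq\|u-v\|_\infty,\qquad d_p(u,v)^p\leq\|u-v\|_\infty^{p-1}d_1(u,v).
\end{equation}
In particular, an increasing sequence in $\E^\infty$ that converges almost everywhere to an element of $\E^\infty$ converges for $d_p$. Lastly, if $u,v\in\E^\infty$ and $z=(1-s)u+sv$ with $0\leq s\leq1$, then
\begin{equation}\label{eq:segment}
d_p(u,z)\leq Cd_p(u,v),
\end{equation}
with $C$ independent of $u,v,s$. Indeed, for $c\geq0$ we have $D(u+c,z)\leq\int(v-u-c)_+\mu_u$ by \eqref{eq:Dupper}, and $D(z+c,u)\leq D(v+c,u)$ because $\min(z+c,u)\geq\min(v+c,u)$. Now use \eqref{eq:dpD} and Theorem~\ref{thm:known}(1).

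\subsection{Equivalences induce isometries}
For a big class $\gamma$, the divisor $N(\gamma)$ is the divisorial part of any current with minimal singularities in $\gamma$. Every closed positive current in $\gamma$ dominates $[N(\gamma)]$, and $N(\gamma)=0$ if $\gamma$ is nef \cite{Bou04}.

\begin{lem}\label{lem:converse}
If $f$ is an equivalence and $h$ solves \eqref{eq:h}, then $f^\sharp u=u\circ f+h$ defines a bijection $\E^p(X,\te)\to\E^p(Y,\eta)$ that preserves $\la$, and hence $d_p$.
\end{lem}

\begin{proof}
For $u\in\PSH(X,\te)$ we have
\[
\pi'^*\eta+dd^c(u\circ\pi+h)=\pi^*\te_u-[N(\pi^*\alpha)]+[N(\pi'^*\beta)]\geq0.
\]
So $u\circ\pi+h$ defines a $\pi'^*\eta$-psh function, and this descends to $Y$. The same construction for $f^{-1}$ gives the inverse map. The bijection $f^\sharp$ preserves the order and commutes with adding constants. It also preserves non-pluripolar products, since they put no mass on proper analytic sets. Hence it preserves the energy classes, the envelopes $P(u,v)$ and the differences of $I$. Therefore it preserves $D$ and $\la$.
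\end{proof}

\section{Potentials that are K\"ahler on the ample locus}\label{sec:K}

Let $\K$ be the set of $w\in\E^\infty$ that are smooth on $\Omega$ with $\te_w>0$ there. Put $\T=C_c^\infty(\Omega)+\R$ and $\K_w=\K\cap(w+\T)$, a convex set. For $w\in\K$, the pair $(\Omega,\te_w)$ is a connected K\"ahler manifold of finite volume, and $\mu_w$ is its normalized volume measure.

\subsection{Approximation}

\begin{lem}\label{lem:dense}
Every $u\in\E^p$ is a decreasing limit of elements of $\K$. For each $w\in\K$, the set $\K_w$ is dense in $\E^p$.
\end{lem}

\begin{proof}
First let $u\in\cH_\te$, normalize $\rho\leq u$, and let $0<\delta<1$. On $\Omega$,
\[
u+\delta e^{\rho-u}=\sup_{0<k\leq\delta}\big((1-k)u+k\rho+k-k\log(k/\delta)\big),
\]
and locally the supremum is attained with $k$ bounded away from $0$. So this function is continuous and strictly $\te$-psh on $\Omega$. By Richberg's theorem (see \cite{Dem92}), it lies within $\delta$ of a smooth strictly $\te$-psh function on $\Omega$, which extends to an element of $\K$. Thus $u$ is a uniform limit of elements of $\K$. For general $u$, take $u_j\searrow u$ with $u_j\in\cH_\te$, and choose $w_j\in\K$ between $u_j+2^{-j}$ and $u_j+2^{1-j}$. Then $w_j\searrow u$.

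It remains to approximate $v\in\K$ by elements of $\K_w$. Normalize $\rho\leq v$ and choose $C$ with $w-C\leq v-2$. Let $v_\delta$ be a regularized maximum of $(1-\delta)v+\delta\rho$ and $w-C$, equal to the maximum where the two differ by at least $1$. Then $v_\delta=w-C$ near $X\setminus\Omega$, so $v_\delta\in\K_w$. As $\delta\searrow0$, the functions $v_\delta$ increase to $v$ on $\Omega$, and so they converge for $d_p$.
\end{proof}

\begin{lem}\label{lem:tangent}
Every $w\in\K$ is regular. If $w_t$ is the weak geodesic from $w$ to $v\in\E^\infty$ and $\xi\in\T$, then
\[
\limsup_{t\to0^+}\frac{d_1(w+t\xi,w_t)}{t}\leq\int|\ell(w,v)-\xi|\,\mu_w .
\]
\end{lem}

\begin{proof}
We have $\mu_{w+t\xi}=(1+O(t))\mu_w$. So \eqref{eq:Dupper} and dominated convergence give
\begin{equation}\label{eq:tangent}
\limsup_{t\to0^+}t^{-1}D(w+t\xi,w_t)\leq\int(\ell(w,v)-\xi)_+\mu_w .
\end{equation}
For constant $\xi=c$ the left side is $D(w+c,v)$. This is one of the two inequalities needed for regularity.

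For the other, take smooth functions $\varphi_j\searrow w$ on $X$, and cutoff functions $0\leq\chi_j\leq1$ in $C_c^\infty(\Omega)$ that equal $1$ on open sets $\Omega_j$ exhausting $\Omega$. Put $z_j=P(\chi_jw+(1-\chi_j)\varphi_j)\in\cH_\te$. Then $w\leq z_j\leq P(\varphi_j)$, so $z_j\to w$ for $d_1$. On $\Omega_j$ we have $z_j=w$, hence $\mu_{z_j}=\mu_w$ and $\ell(z_j,v)\geq\ell(w,v)$ there. Since $z_j$ is regular,
\[
D(z_j+c,v)\geq\int_{\Omega_j}(\ell(w,v)-c)_+\mu_w .
\]
Letting $j\to\infty$ shows that $w$ is regular.

Consequently $I(w_t)-I(w+t\xi)=t\int(\ell(w,v)-\xi)\mu_w+O(t^2)$. Together with \eqref{eq:tangent} this proves the estimate.
\end{proof}

\subsection{Short geodesics}
For $w\in\K$ and $\xi,\zeta\in\T$, put $\Gamma_w(\xi,\zeta)=\mathrm{Re}\langle\partial\xi,\partial\zeta\rangle_{\te_w}\in C_c^\infty(\Omega)$. A smooth path $a_t$ in $\K_w$ is a subgeodesic if and only if $\ddot a_t\geq\Gamma_{a_t}(\dot a_t,\dot a_t)$.

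The error terms below are uniform in the following sense. The elements of $\T$ may vary in a $C^\infty$-bounded family of functions that are constant outside a fixed compact set $K\subset\Omega$. The base point $w$ may vary by such a family, as long as $\te_w$ stays uniformly positive on $K$. Errors in potentials are measured in the uniform norm.

\begin{lem}\label{lem:short}
Let $w\in\K$ and $\xi\in\T$. For small $s>0$, the weak geodesic from $w$ to $w+s\xi$ satisfies
\[
u_t=w+ts\xi-\tfrac12t(1-t)s^2\,\Gamma_w(\xi,\xi)+t(1-t)\,O(s^3).
\]
\end{lem}

\begin{proof}
Let $a_t$ be the sum of the first three terms. Then $\ddot a_t-\Gamma_{a_t}(\dot a_t,\dot a_t)=O(s^3)$. For large $C$, the path $a_t-Cs^3t(1-t)$ is therefore a subgeodesic, so it lies below $u_t$. For the same $C$, the path $b_t=a_t+Cs^3t(1-t)$ satisfies $\ddot b_t<\Gamma_{b_t}(\dot b_t,\dot b_t)$.

By convexity $u_t\leq w+ts\xi$. So the upper semicontinuous function $u-b$ on $\Omega\times[0,1]$ is nonpositive outside $K\times(0,1)$. If it were positive somewhere, it would attain its maximum in $K\times(0,1)$. At that point, $b$ plus a constant would be a smooth function touching a subgeodesic from above. This forces $\ddot b\geq\Gamma_b(\dot b,\dot b)$ there, a contradiction.
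\end{proof}

In particular $\ell(w,w+s\xi)=s\xi+O(s^2)$. As $w$ is regular, $s^{-1}\la(w,w+s\xi)\to\xi^*$, the rearrangement being taken with respect to $\mu_w$. Since $\T$ is dense in $L^p(\mu_w)$, we obtain:

\begin{cor}\label{cor:span}
If $O\subset\E^p$ is open and nonempty, then the positive multiples of the spectra $\la(u,v)$ with $u,v\in O$ are dense in $\W^p$.
\end{cor}

\subsection{Poles of small energy}

\begin{lem}\label{lem:poles}
Let $w\in\K$. Every $d_p$-neighborhood of $w$ contains potentials $w'\leq w$ of each of the following two kinds.
\begin{enumerate}
\item For a given $x\in\Omega$ and a given neighborhood $V\Subset\Omega$ of $x$: $w'(x)=-\infty$, $w'=w$ outside $V$, and $w-w'$ is bounded outside every neighborhood of $x$.
\item $w'$ is locally bounded on $\Omega$, and $w'-w$ tends to $-\infty$ at $X\setminus\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $\psi=w+\delta\chi\log|z|$, where $z$ are coordinates centered at $x$, $\chi$ is a cutoff function supported near $x$, and $\delta$ is small. For (2), let $\psi=\rho-C$ with $C$ large. In both cases $\psi$ is $\te$-psh and $\psi\leq w$. Given $\delta_k\in(0,1)$, put
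\[
w_N=w+\sum_{k=1}^N2^{-k}\max\big(\delta_k(\psi-w),-2^k\big).
\]
This is a convex combination of elements of $\E^\infty$. As $\delta_N\searrow0$, it increases to $w_{N-1}$ almost everywhere. So we can choose the $\delta_N$ successively with $d_p(w_N,w_{N-1})<2^{-N}\ee$. By completeness, $w_N$ decreases to some $w'\in\E^p$ with $d_p(w,w')\leq\ee$. We have $\psi\leq w'\leq w$, and $w'-w\to-\infty$ as $\psi-w\to-\infty$.
\end{proof}

\begin{cor}\label{cor:unique}
Let $O\subset\E^p$ be open and nonempty, and let $u,v\in\E^p$. If $\la(w,u)=\la(w,v)$ for all $w\in O$, then $u=v$.
\end{cor}

\begin{proof}
Take $w\in\K\cap O$ and $x\in\Omega$. Choose $w'$ as in Lemma~\ref{lem:poles}(1), so close to $w$ that $w_M=\max(w',w-M)\in O$ for all $M>0$. The function $u-w$ is bounded above and upper semicontinuous on $\Omega$. Hence
\[
u(x)-w(x)=\lim_{M\to\infty}\big(\sup(u-w_M)-M\big),
\]
and the right side is determined by the spectra $\la(w_M,u)$.
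\end{proof}

\section{Isometries preserve weak geodesics}\label{sec:geod}

\begin{thm}\label{thm:geod}
Let $F$ be an isometry from an open ball $B=B(u_*,R)\subset\E^p(X,\te)$ onto the ball $B(Fu_*,R)\subset\E^q(Y,\eta)$. Then $F$ is affine on $B(u_*,R/2)$.
\end{thm}

If $p>1$ or $q>1$, this follows from the convexity of balls and the uniqueness in Theorem~\ref{thm:known}(2). So let $p=q=1$. For $u,v\in B$, let $\gamma_t(u,v)$ be the preimage under $F$ of the weak geodesic from $Fu$ to $Fv$. These paths are $d_1$-geodesics, they depend continuously on their endpoints, and their subsegments are paths of the same kind. The distance between two of them, constant paths included, is convex in $t$. Recall also that $d_1(u,v)\geq I(v)-I(u)$, with equality exactly when $u\leq v$.

\begin{lem}\label{lem:vertical}
If $w$ and $w+c$ lie in $B$, then $\gamma_t(w,w+c)=w+tc$.
\end{lem}

\begin{proof}
By bisection and density, it is enough to show that $m=\gamma_{1/2}(w-c,w+c)$ equals $w$ when $w\in\K$, $c>0$ and $w\pm c\in B$. From $d_1(w-c,m)=d_1(m,w+c)=c$ we get $w-c\leq m\leq w+c$ and $I(m)=I(w)$. Convexity of the distance then gives
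\begin{equation}\label{eq:straight}
D(v,m)\leq\tfrac12D(v,w-c)+\tfrac12D(v,w+c)\qquad(v\in B).
\end{equation}
Put $\zeta=\ell(w,m)$. Then $|\zeta|\leq c$ and $\int\zeta\mu_w=0$. We will show that $\zeta(x)\leq0$ at every Lebesgue point $x\in\Omega$ of $\zeta$. It then follows that $d_1(w,m)=\int|\zeta|\mu_w=0$.

Take coordinates $z$ centered at $x$ and let $V_r=\{|z|<r\}$. Fix a cutoff function $0\leq\chi\leq1$ on the unit ball that equals $1$ near $0$. For $M>0$ and small $r$, put
\[
g=\max\big(\delta r^2\chi(z/r)\log|z/r|,\,-M\big).
\]
By scaling, there is $\delta>0$, independent of $r$ and $M$, such that $w+g\in\E^\infty$. The weak geodesic from $w$ to $w+g$ lies between $\max(w+g,w-tM)$ and $w$. So $k=-\ell(w,w+g)$ satisfies $0\leq k\leq M$ and vanishes outside $V_r$.

For small $r$, the function $g$ is psh near the closed ball $\{g=-M\}$, and $(dd^cg)^n$ has mass $c_n(\delta r^2)^n$ on this ball. We also have $\te_{w+g}^n\geq(dd^cg)^n$ there. Hence \eqref{eq:energy} gives
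\begin{equation}\label{eq:well}
\int k\,\mu_w=I(w)-I(w+g)\geq\frac1{n+1}\int(-g)\,\mu_{w+g}\geq\kappa M\mu_w(V_r),
\end{equation}
with $\kappa>0$ independent of $r$ and $M$.

For $s\geq0$ let $v_s=w+g+c+s$. The envelope $P(v_s,w+c)$ lies between $w+g+c$ and $w+c$, so its distance from $w+c$ is at most $M\mu_w(V_r)$. For small $r$ it therefore belongs to $B$, for every $s$. Also $D(P(v_s,w+c),u)=D(v_s,u)$ whenever $u\leq w+c$. Thus \eqref{eq:straight} holds with $v=v_s$, and Lemma~\ref{lem:regular} turns it into
\[
\int(k+\zeta-c-s)_+\mu_w\leq\frac12\int\big((k-2c-s)_++(k-s)_+\big)\mu_w .
\]
Integrating over $s\geq0$ gives
\[
\int_{V_r}(k+\zeta-c)_+^2\,\mu_w\leq\frac12\int_{V_r}\big((k-2c)_+^2+k^2\big)\mu_w\leq\int_{V_r}(k^2-2ck+2c^2)\,\mu_w .
\]
By convexity $(k+\zeta-c)_+^2\geq k^2+2k(\zeta-c)$. We conclude that $\int k\zeta\,\mu_w\leq c^2\mu_w(V_r)$.

Suppose that $\zeta(x)>0$. Letting $r\to0$ and using \eqref{eq:well} and $0\leq k\leq M$, we get $\kappa M\zeta(x)\leq c^2$. This is false for large $M$.
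\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geod}]
Let $u,v\in\E^\infty\cap B(u_*,R/2)$ satisfy $\|u-v\|_\infty\leq c<R/6$. Write $\gamma_t=\gamma_t(u,v)$, and let $u_t$ be the weak geodesic from $u$ to $v$. The functions $d_1(u-c,\gamma_t)$ and $d_1(\gamma_t,u+c)$ are convex. Their sum is at least $2c$ and equals $2c$ at both ends. So the sum is constant and both functions are affine. Hence $u-c\leq\gamma_t\leq u+c$, and $I(\gamma_t)$ is affine.

Let $|\tau|\leq c$. The path $z_t=P(u,v-\tau)+t\tau$ stays within $3c$ of $u$, so it lies in $B$. By Lemma~\ref{lem:vertical} it equals $\gamma_t(z_0,z_1)$. Therefore $D(\gamma_t,z_t)$ is convex. It vanishes at both ends, so $z_t\leq\gamma_t$. Now \eqref{eq:legendre} gives $u_t\leq\gamma_t$. The energies agree, so $u_t=\gamma_t$.

Thus $F$ sends any weak geodesic with endpoints in $\E^\infty\cap B(u_*,R/2)$ to a path that is a weak geodesic on all short subintervals. Such a path is a subgeodesic with affine energy, so it is the weak geodesic between its endpoints. The general case follows by density.
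\end{proof}

\section{Affine maps and holonomy}\label{sec:hol}

In this section $B\subset\E^p(X,\te)$ is an open ball and $F:B\to\E^q(Y,\eta)$ is affine and Lipschitz. Put $\Lambda(u,v)=\la(Fu,Fv)\in\W^q$. This function is Lipschitz in each variable, for $d_p$ and hence for the uniform norm. It satisfies parts (3) and (4) of Theorem~\ref{thm:spectrum}. Errors in $\Lambda$ are measured in $L^q(0,1)$. Base points are kept at a positive distance from the complement of $B$.

\subsection{Parallel transport}

\begin{lem}\label{lem:N}
For $w\in\K\cap B$ and $\xi\in\T$, the limit $N_w(\xi)=\lim_{s\to0^+}s^{-1}\Lambda(w,w+s\xi)$ exists in $\W^q$, and
\begin{equation}\label{eq:N}
\Lambda(w,w+s\xi)=sN_w\big(\xi-\tfrac s2\Gamma_w(\xi,\xi)\big)+O(s^3).
\end{equation}
The map $N_w$ extends to a positively homogeneous Lipschitz map $L^p(\mu_w)\to\W^q$, with Lipschitz constant independent of $w$.
\end{lem}

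\begin{proof}
Put $e(s)=w+s\xi+\frac12s^2\Gamma_w(\xi,\xi)$. By Lemma~\ref{lem:short}, the weak geodesic from $w$ to $e(s)$ equals $e(ts)+O(ts^3)$ at time $t$. Hence
\[
s^{-1}\Lambda(w,e(s))=(ts)^{-1}\Lambda(w,e(ts))+O(s^2),\qquad0<t\leq1.
\]
So these quotients converge as $s\to0$. Since $e(s)=w+s\xi+O(s^2)$, the limit $N_w(\xi)$ exists, and $\Lambda(w,e(s))=sN_w(\xi)+O(s^3)$. Replacing $\xi$ by $\xi-\frac s2\Gamma_w(\xi,\xi)$ gives \eqref{eq:N}. Finally, Theorem~\ref{thm:known}(1) gives $d_p(w+s\xi,w+s\xi')\leq Cs\|\xi-\xi'\|_{L^p(\mu_w)}$ for small $s$, which proves the Lipschitz bound.
\end{proof}

Let $w_t=w+t\zeta$ be a segment in $\K_w$. A family $\xi_t\in\T$ is \emph{parallel} for Mabuchi's connection if $\dot\xi_t=\Gamma_{w_t}(\zeta,\xi_t)$. Equivalently $\xi_t=\xi_0\circ\phi_t^{-1}$, where $\phi_t$ is the flow of the compactly supported vector field $-\Gamma_{w_t}(\zeta,\cdot)$. By Cartan's formula $\phi_t^*\te_{w_t}=\te_w$. In particular, the distribution of $\xi_t$ with respect to $\mu_{w_t}$ does not depend on $t$.

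\begin{lem}\label{lem:parallel}
If the segment $w_t$ lies in $B$ and $\xi_t$ is parallel, then $N_{w_t}(\xi_t)$ is constant.
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma_w$. For $\xi\in\T$ and small $s>0$, consider the triangle with vertices
\[
z_0=w-s\zeta+s^2\Gamma(\zeta,\zeta),\qquad z_1=w+s\zeta,\qquad z_2=z_1+2s\xi+2s^2\Gamma(\zeta+\xi,\xi).
\]
By Lemma~\ref{lem:short}, the midpoint of the weak geodesic from $z_0$ to $z_i$ is
\[
m_i=\tfrac12(z_0+z_i)-\tfrac18\Gamma(z_i-z_0,z_i-z_0)+O(s^3).
\]
This gives $m_1=w+O(s^3)$ and $m_2=w+s\xi+\frac12s^2\Gamma(\xi,\xi)+O(s^3)$. By Lemma~\ref{lem:N},
\[
\Lambda(m_1,m_2)=sN_w(\xi)+O(s^3),\qquad\tfrac12\Lambda(z_1,z_2)=sN_{w+s\zeta}\big(\xi+s\Gamma(\zeta,\xi)\big)+O(s^3).
\]
Theorem~\ref{thm:spectrum}(4) says that $\Lambda(m_1,m_2)\prec\frac12\Lambda(z_1,z_2)$. So for every $m\in[0,1]$,
\[
S_m\big(N_w(\xi)\big)\leq S_m\big(N_{w+s\zeta}(\xi+s\Gamma(\zeta,\xi))\big)+O(s^2).
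\]
Apply this at every point of the segment, with both $\zeta$ and $-\zeta$. The function $y(t)=S_m(N_{w_t}(\xi_t))$ then satisfies $|y(t+s)-y(t)|=O(s^2)$, so it is constant. The numbers $S_m$ determine an element of $\W^q$.
\end{proof}

\subsection{Rearrangement invariance}
The next lemma is a form of Katok's approximation lemma \cite{Kat73}; see also \cite{OW05,Lem22}. We include a proof because $\Omega$ need not be compact.

\begin{lem}\label{lem:katok}
Let $w\in\K$, and let $N$ be a continuous map from $L^p(\mu_w)$ to a metric space. If $N$ is invariant under compactly supported Hamiltonian diffeomorphisms of $(\Omega,\te_w)$, then $N(\xi)$ depends only on the distribution of $\xi$.
\end{lem}

\begin{proof}
The measure preserving transformations that leave $N$ invariant form a group $\mathcal G$, closed under convergence in measure. Divide a cube $Q$ in a Darboux chart into equal cells. Two adjacent cells have the form $Q_1\times Q'$ and $Q_2\times Q'$, where $Q_1,Q_2$ are adjacent squares in a symplectic coordinate plane. There is a planar Hamiltonian isotopy, supported inside the rectangle $Q_1\cup Q_2$, whose time one map exchanges slightly shrunken copies of $Q_1$ and $Q_2$ by translations. Multiply its Hamiltonian by a cutoff function that equals $1$ on most of $Q'$. In the limit we find that the exchange of the two cells lies in $\mathcal G$. So $\mathcal G$ contains all permutations of cells. By the weak approximation theorem \cite{Hal56}, it contains every measure preserving transformation supported in $Q$.

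Any two Darboux cubes are joined by a chain of overlapping ones. An exchange of two disjoint sets of small equal measure, one in each end of the chain, is a product of exchanges inside single cubes, obtained by passing through the overlaps. By subdividing and taking limits, we see that $\mathcal G$ contains every exchange of two disjoint sets of equal measure. Two simple functions with the same distribution differ by finitely many such exchanges, and the general case follows by continuity.
\end{proof}

\begin{thm}\label{thm:Phi}
There are a ball $B_0\subset B$ with the same center and a positively homogeneous Lipschitz map $\Phi:\W^p\to\W^q$ such that
\[
\la(Fu,Fv)=\Phi(\la(u,v))\qquad(u,v\in B_0).
\]
Moreover $\Phi$ preserves $\prec$, and for $\la,\la'\in\W^p$,
\begin{equation}\label{eq:Phi}
\Phi(\la+\la')\prec\Phi(\la)+\Phi(\la'),\qquad\Phi((-\la)^*)=(-\Phi(\la))^*.
\end{equation}
\end{thm}

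\begin{proof}
\emph{Step 1: $N_w$ is invariant under Hamiltonian diffeomorphisms.} Let $w\in\K\cap B$, and let $\{\cdot,\cdot\}$ be the Poisson bracket of $\te_w$. We claim that for all $H\in C_c^\infty(\Omega)$ and $\xi\in\T$,
\begin{equation}\label{eq:ham}
N_w(\xi+t\{H,\xi\})=N_w(\xi)+o(t)\qquad(t\to0).
\end{equation}
Since $N_w$ is Lipschitz, \eqref{eq:ham} holds for a given $H$ and all $\xi$ if and only if the flow of $H$ preserves $N_w$. Composing flows shows that the functions $H$ with this property form a vector space.

The curvature of Mabuchi's connection is a nonzero constant multiple of $\{\{\zeta_1,\zeta_2\},\xi\}$, by a pointwise computation \cite{Mab87,Sem92,Don99}. So parallel transport around the small parallelogram at $w$ with sides $s\zeta_1$ and $s\zeta_2$ takes $\xi$ to
\[
\xi+c\,s^2\{\{\zeta_1,\zeta_2\},\xi\}+O(s^3),\qquad c\neq0.
\]
Lemma~\ref{lem:parallel}, used with both orientations, proves \eqref{eq:ham} for $H=\{\zeta_1,\zeta_2\}$.

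If $\int H\mu_w=0$, then $H\te_w^n$ has a compactly supported primitive, because $\Omega$ is connected. This primitive can be written as a finite sum $\sum\zeta_j\,d\zeta_j'\wedge\te_w^{n-1}$ with $\zeta_j,\zeta_j'\in C_c^\infty(\Omega)$. So $H$ is a sum of brackets. For general $H$ and given $\xi$, we can make the integral vanish without changing $\{H,\xi\}$. We subtract a constant if $\Omega=X$, and a function supported away from the support of $d\xi$ otherwise. This proves \eqref{eq:ham}. It follows that $N_w(\xi\circ\phi_t)$ has zero derivative along every compactly supported Hamiltonian isotopy $\phi_t$.

\emph{Step 2: definition of $\Phi$.} By Lemma~\ref{lem:katok}, $N_w(\xi)=\Phi_w(\xi^*)$ for a map $\Phi_w:\W^p\to\W^q$. The probability space $(\Omega,\mu_w)$ is isomorphic to $(0,1)$, so $\Phi_w$ is Lipschitz and positively homogeneous. By \eqref{eq:segment}, we can choose $B_0$ so that line segments with endpoints in $\E^\infty\cap B_0$ lie in $B$. Fix $w_*\in\K$. Lemma~\ref{lem:parallel} shows that $\Phi_w$ is the same map $\Phi$ for all $w\in\K_{w_*}\cap B_0$.

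Take such a $w$, let $v\in\E^\infty\cap B_0$, and let $w_t$ be the weak geodesic from $w$ to $v$. Then $\Lambda(w,v)=t^{-1}\Lambda(w,w_t)$. For $\xi\in\T$, Lemma~\ref{lem:tangent} and \eqref{eq:interp} give
\[
\|\Lambda(w,v)-N_w(\xi)\|_q^p\leq C\big(\|v-w\|_\infty+\|\xi\|_\infty\big)^{p-1}\int|\ell(w,v)-\xi|\,\mu_w .
\]
Let $\xi$ tend to $\ell(w,v)$ boundedly and almost everywhere. We get $\Lambda(w,v)=\Phi(\ell(w,v)^*)=\Phi(\la(w,v))$. By Lemma~\ref{lem:dense} and continuity, this identity holds on $B_0\times B_0$.

\emph{Step 3: properties of $\Phi$.} Lemmas~\ref{lem:N} and \ref{lem:parallel} give
\[
\Lambda(w+s\xi,w+s\xi+s\zeta)=sN_w(\zeta)+O(s^2).
\]
So parts (3) and (1) of Theorem~\ref{thm:spectrum} yield $N_w(\xi+\zeta)\prec N_w(\xi)+N_w(\zeta)$ and $N_w(-\xi)=(-N_w(\xi))^*$. These relations extend to $L^p(\mu_w)$ and imply \eqref{eq:Phi}.

Suppose that $\la\prec\la'$. Let $\la_k,\la_k'$ be obtained by averaging over $k$ equal subintervals. Then $\la_k\prec\la_k'$. By the theorems of Hardy--Littlewood--P\'olya and Birkhoff, $\la_k$ is a convex combination of rearrangements of $\la_k'$. The subadditivity of $N_w$ gives $\Phi(\la_k)\prec\Phi(\la'_k)$, and we let $k\to\infty$.
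\end{proof}

\subsection{The invertible case}
The cone $\W^2$ is the Wasserstein space of the line, and it has a one parameter group of exotic isometries \cite{Klo10}. In the next proof they are ruled out by the second identity in \eqref{eq:Phi}.

\begin{thm}\label{thm:linear}
Suppose in addition that $F$ is bi-Lipschitz onto an open set. Then $p=q$, and there are $a>0$ and $b\neq0$ such that $\Phi(\la)=a(\la-\bar\la)+b\bar\la$.
\end{thm}

\begin{proof}
The inverse of $F$ is affine on balls contained in $F(B)$, so it has an associated map $\Psi:\W^q\to\W^p$ near the image of the center. By Corollary~\ref{cor:span}, $\Phi$ and $\Psi$ are inverse to each other. Applying $\Psi$ to the first relation in \eqref{eq:Phi} gives
\[
\la+\la'\prec\Psi\big(\Phi(\la)+\Phi(\la')\big)\prec\la+\la'.
\]
So $\Phi$ is additive. In particular the nonincreasing functions $\Phi(1)$ and $\Phi(-1)$ add up to $0$, and hence $\Phi(1)$ is a constant $b\neq0$. From $\bar\la\prec\la$ we see that $\Phi(\la)$ has mean $b\bar\la$.

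Thus $\Phi$ is an isomorphism between the subcones of functions with mean zero. Their extreme rays are spanned by the functions
\[
e_m=\tfrac1m\mathbf 1_{(0,m)}-\tfrac1{1-m}\mathbf 1_{(m,1)},\qquad0<m<1.
\]
Indeed, a function with more than two values splits nontrivially as $\min(\la,c)+(\la-c)_+$, and we may subtract the means. So $\Phi(e_m)=r(m)e_{g(m)}$, with $r>0$ and $g$ a bijection of $(0,1)$.

Put $T(k,m)=S_k(e_m)=\min\big(\frac km,\frac{1-k}{1-m}\big)$. For $t>0$, we have $e_k\prec te_m$ if and only if $t\,T(k,m)\geq1$. Both $\Phi$ and $\Psi$ preserve $\prec$, so
\begin{equation}\label{eq:tent}
T(k,m)=\frac{r(m)}{r(k)}\,T(g(k),g(m)).
\end{equation}
On the other hand,
\[
T(k,m)\,T(m,k)=\exp\Big(-\Big|\log\frac k{1-k}-\log\frac m{1-m}\Big|\Big).
\]
So $g$ is an isometry of $\R$ in the coordinate $\log\frac m{1-m}$. Since $(-e_m)^*=e_{1-m}$, the second identity in \eqref{eq:Phi} gives $g(1/2)=1/2$. Hence $g(m)=m$ for all $m$, or $g(m)=1-m$ for all $m$. In both cases \eqref{eq:tent} shows that $r$ is constant.

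Step functions are dense, so we have proved that $\Phi(\la)=(a(\la-\bar\la)+b\bar\la)^*$ with $a=\pm r$. This map sends $\W^p$ onto $\W^p$. Therefore $p=q$.

It remains to show that $a>0$. On $B_0$ put
\begin{equation}\label{eq:G}
G(u)=F(u)+(a-b)I(u),\qquad\text{so that}\qquad\la(Gu,Gv)=(a\la(u,v))^*.
\end{equation}
The function $I\circ F-bI$ is constant on $B_0$. So $G$ is the composition of $F$ with a map $v\mapsto v+(a/b-1)I(v)+\mathrm{const}$, which is a homeomorphism of $\E^p(Y,\eta)$. Hence $G(B_0)$ is open, and we can choose $u\in B_0$ with $Gu=P(\varphi)\in\cH_\eta$.

By Hartogs' lemma, $\sup(v-Gu)=\sup_Y(v-\varphi)$ is continuous in $v$. If $a<0$, then $|a|\sup(u-u')=\sup(Gu'-Gu)$, so $u'\geq u-1$ for all $u'$ near $u$. But by Lemma~\ref{lem:poles}(1), every neighborhood of $u$ contains a potential with a pole at a point where $u$ is finite. So $a>0$.
\end{proof}

\section{From the spectrum to the manifold}\label{sec:points}

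\begin{thm}\label{thm:points}
Let $G:O\to O'$ be a bijection between nonempty open subsets of $\E^p(X,\te)$ and $\E^p(Y,\eta)$ that preserves $\la$. Then $G$ is the restriction of $f^\sharp$, for an equivalence $f$ from $(Y,\beta)$ to $(X,\alpha)$ or to $(\bar X,-\alpha)$ and a solution $h$ of \eqref{eq:h}.
\end{thm}

The proof takes up this section. Subscripts $X$ and $Y$ distinguish the objects attached to the two manifolds.

\subsection{A domain closed under maxima}
Choose $u_0\in\cH_\te\cap O$ and put $v_0=Gu_0$. By Hartogs' lemma, $u\mapsto\sup(u-u_0)$ is continuous. So $v\mapsto\sup(v-v_0)$ is continuous at $v_0$. Hence any sequence in $\cH_\eta$ that decreases to $v_0$ converges uniformly. It follows that $v_0$ has minimal singularities and that $v\mapsto\sup(v-v_0)$ is continuous everywhere.

Choose $r>0$ with $B(u_0,r)\subset O$ and $B(v_0,r)\subset O'$, and put
\[
\D=\{u\in B(u_0,r):u\leq u_0\}+\R=\big\{u\in\E^p:d_p\big(u-\sup(u-u_0),u_0\big)<r\big\}.
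\]
The second description shows that $\D$ is open. The first shows that it is closed under $\max$, since $u\leq\max(u,u'-c)\leq u_0$ whenever $u,u'\leq u_0$ and $c\geq0$. Define $\D'$ from $v_0$ in the same way.

The rule $G(u+c)=G(u)+c$ defines a bijection $\D\to\D'$ that preserves $\la$ and agrees with $G$ on $\D\cap O$. We still call it $G$. It is an isometry and an order isomorphism. So it commutes with $\max$ and with decreasing pointwise limits in $\D$, and it preserves minimal singularities. By Lemma~\ref{lem:dense}, each element of $\D$ is a decreasing limit of elements of $\K_X\cap\D$. From now on the roles of $X$ and $Y$ are symmetric.

\subsection{Recovering the points}
Say that $x\in\Omega_X$ and $y\in\Omega_Y$ \emph{correspond} if there is $c\in\R$ such that $G(u)(y)=u(x)+c$ for all $u\in\D$. By Lemma~\ref{lem:poles}(1), each point corresponds to at most one point.

\begin{lem}\label{lem:minimal}
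Let $x\in\Omega_X$ and $y\in\Omega_Y$. If there is $C$ such that $u(x)\leq G(u)(y)+C$ for all $u\in\K_X\cap\D$, then $x$ and $y$ correspond.
\end{lem}

\begin{proof}
By decreasing limits, the inequality holds on $\D$. So $L(v)=G^{-1}(v)(x)$ satisfies $L(v)\leq v(y)+C$ on $\D'$. Let $v_1,v_2\in\K_Y\cap\D'$ with $v_1(y)<v_2(y)$. By Lemma~\ref{lem:poles}(1), there is $v_1'\in\D'$ with $v_1'(y)=-\infty$ that equals $v_1$ outside $\{v_1<v_2\}$. Then $v_1\leq\max(v_1',v_2)$ and $L(v_1')=-\infty$. Hence $L(v_1)\leq L(v_2)$.

Since $L$ commutes with adding constants, it follows that $L(v)=v(y)+c$ on $\K_Y\cap\D'$ for a fixed $c\in\R$. Decreasing limits extend this to $\D'$.
\end{proof}

\begin{lem}\label{lem:homeo}
The correspondence is a homeomorphism $f:Y_0\to X_0$ between open sets whose complements are complete pluripolar.
\end{lem}

\begin{proof}
Fix $w\in\K_X\cap\D$, and let $\sigma\in\D$ be a potential given by Lemma~\ref{lem:poles}(2). We claim that the set of points of $\Omega_Y$ that correspond to some point is
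\[
Y_0=\{y\in\Omega_Y:G(\sigma)(y)>-\infty\}=\{G(\sigma)+\rho_Y>-\infty\}.
\]
One inclusion holds because $\sigma$ is finite on $\Omega_X$.

Conversely, suppose that $y\in\Omega_Y$ corresponds to no point, and let $A>0$. By Lemma~\ref{lem:minimal}, for each $x\in\Omega_X$ there is $u_x\in\K_X\cap\D$ with $G(u_x)(y)=0$ and $u_x(x)>\sigma(x)+A$. The last inequality persists near $x$. Outside a compact subset of $\Omega_X$ we have $\sigma+A\leq w-G(w)(y)$. So for finitely many points $x_i$,
\[
\sigma+A\leq\max\big(u_{x_1},\dots,u_{x_k},\,w-G(w)(y)\big).
\]
Applying $G$ and evaluating at $y$ gives $G(\sigma)(y)\leq-A$. As $A$ is arbitrary, the claim follows.

We thus have maps $f:Y_0\to\Omega_X$ and $h:Y_0\to\R$ with
\begin{equation}\label{eq:pointwise}
G(u)=u\circ f+h\quad\text{on }Y_0,\qquad u\in\D.
\end{equation}

Let $y\in Y_0$, and let $V\Subset\Omega_X$ be a neighborhood of $f(y)$. Choose $w'\in\D$ as in Lemma~\ref{lem:poles}(1), with its pole at $f(y)$. Then $G(w')(y)=-\infty$, while $G(w)$ is locally bounded on $\Omega_Y$. So $G(w')<G(w)$ on a neighborhood $V'\subset\Omega_Y$ of $y$. For large $C$ we have $w\leq\max(w',\sigma+C)$, and hence $G(w)\leq G(\sigma)+C$ on $V'$. This shows that $V'\subset Y_0$. On $V'$ we have $w'\circ f<w\circ f$, so $f(V')\subset V$. Therefore $Y_0$ is open and $f$ is continuous. The same arguments apply to $G^{-1}$.
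\end{proof}

In particular $\dim Y=n$, and $X_0$ and $Y_0$ are connected.

\subsection{Recovering the complex structure and the class}

\begin{lem}\label{lem:holo}
After replacing $(X,\te)$ by $(\bar X,-\te)$ if necessary, $f:Y_0\to X_0$ is biholomorphic, $h$ is smooth, and $\eta+dd^ch=f^*\te$ on $Y_0$.
\end{lem}

\begin{proof}
Work in corresponding small connected open sets, on which $\te=dd^c\phi$ and $\eta=dd^c\phi'$. Put $k=h-\phi\circ f+\phi'$. Let $\psi$ be a smooth psh function on the chart in $X_0$, and let $x$ be a point of that chart. Choose $w\in\K_X\cap\D$, and let $w'$ be close to $w$ as in Lemma~\ref{lem:poles}(1), for a small neighborhood $V$ of $x$.

For large $C$, the function $\max(w',\psi-\phi-C)$ near $\overline V$ glues with $w$ to give a $\te$-psh function $u$. It satisfies $w'\leq u\leq w$, so $u\in\D$, and it equals $\psi-\phi-C$ near $x$. By \eqref{eq:pointwise}, $\psi\circ f+k$ is psh near $f^{-1}(x)$. As $x$ is arbitrary, it is psh on the whole open set. Taking $\psi=0$ shows that $k$ is psh. Replacing $\psi$ by $j\psi$, dividing by $j$ and letting $j\to\infty$ shows that $\psi\circ f$ is psh.

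So $f$ pulls back pluriharmonic functions to pluriharmonic functions. If $g$ is holomorphic, then $g\circ f$ and its square are pluriharmonic, which gives
\[
\partial(g\circ f)\wedge\bar\partial(g\circ f)=0.
\]
Since $g\circ f$ is real analytic, it is holomorphic or antiholomorphic. Apply this to the linear functions of the coordinates. A vector space is not the union of two proper subspaces, so $f$ is locally holomorphic or antiholomorphic. The two cases exclude each other and $Y_0$ is connected, so the same case occurs everywhere.

After conjugation, $f$ is biholomorphic. The argument above, applied to $G^{-1}$, shows that $-k$ is psh as well. So $k$ is pluriharmonic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
We first extend $f$ to a bimeromorphic map. The function $v=\rho_X\circ f+h$ is smooth and $\eta$-psh on $Y_0$, and $v\leq v_0+C$. So it extends to an $\eta$-psh function on $Y$. On $Y_0$ we have $\eta_v\geq\ee f^*\om_X$, and therefore
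\[
\int_{Y_0}(\om_Y+\ee f^*\om_X)^n\leq\int_{Y_0}(\om_Y+\eta_v)^n\leq\Vol(\om_Y+\eta)<\infty.
\]
Thus the graph $\Sigma$ of $f$ is a connected closed complex submanifold of $Y_0\times X$ with finite volume. The complement of $Y_0\times X$ is closed and complete pluripolar. By the Skoda--El Mir theorem, the extension of $[\Sigma]$ by zero is a closed current on $Y\times X$. By Siu's theorem, the points where its Lelong number is at least $1$ form an analytic set of dimension at most $n$. See \cite[Chapter III]{Dem12} for both results.

Let $\Sigma'$ be the irreducible component of this set that contains $\Sigma$. Removing a closed pluripolar set does not disconnect the regular part of $\Sigma'$. So $\Sigma'\cap(Y_0\times X)$ is irreducible, and hence equals $\Sigma$. In the same way $\Sigma'\cap(Y\times X_0)=\Sigma$. Both projections of $\Sigma'$ therefore have degree one, so $f$ is bimeromorphic.

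Let $Z$ be a K\"ahler resolution of $\Sigma'$, with projections $\pi$ and $\pi'$, and put $Z_0=\pi^{-1}(X_0)=\pi'^{-1}(Y_0)$. The currents $T=\pi^*\te_{u_0}$ and $T'=\pi'^*\eta_{v_0}$ have minimal singularities in their classes, and they agree on $Z_0$ by Lemma~\ref{lem:holo}. Outside the analytic set $A=\pi^{-1}(X\setminus\Omega_X)$, the current $T$ has locally bounded potentials, so it puts no mass on pluripolar sets there. Hence
\[
\mathbf 1_{Z\setminus Z_0}T=\mathbf 1_AT=[N(\pi^*\alpha)],
\]
and similarly for $T'$. We conclude that $T-[N(\pi^*\alpha)]=T'-[N(\pi'^*\beta)]$. This says that $f$ is an equivalence and that $h=v_0-u_0\circ f$ solves \eqref{eq:h}.

By \eqref{eq:pointwise}, $G=f^\sharp$ on the nonempty open set $\D\cap O$. Both maps preserve $\la$. So for $u\in O$, the potentials $Gu$ and $f^\sharp u$ have the same spectrum relative to every element of $G(\D\cap O)$. Corollary~\ref{cor:unique} gives $Gu=f^\sharp u$.
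\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
By Theorem~\ref{thm:linear}, $p=q$, and near each point of $U$ the map $G$ in \eqref{eq:G} multiplies spectra by some $a>0$. Then $u\mapsto G(u/a)$ preserves spectra on an open subset of $\E^p(X,a\te)$. By Theorem~\ref{thm:points}, $F$ agrees locally with a map of the form \eqref{eq:standard}.

Maps of this form are homeomorphisms of the whole spaces. Suppose that two of them, $F_1$ and $F_2$, agree on a nonempty open set. By Corollary~\ref{cor:span} they have the same constants $a$ and $b$. So $F_2^{-1}F_1$ preserves $\la$ and fixes an open set pointwise. By Corollary~\ref{cor:unique} it is the identity. As $U$ is connected, a single formula holds on all of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $F$ sends small balls onto balls, so it is locally affine by Theorem~\ref{thm:geod}. Hence $p=q$ and $F$ has the form \eqref{eq:standard}. By Corollary~\ref{cor:span}, such a map preserves distances on an open set if and only if
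\[
\|a(\la-\bar\la)+b\bar\la\|_p=\|\la\|_p\qquad\text{for all }\la\in\W^p,
\]
and then it preserves distances everywhere. Functions with mean zero give $a=1$, and constants give $b=\pm1$. If $b=-1$, then $\la=\mathbf 1_{(0,1/4)}$ gives $2^{-p}=1/4$, so $p=2$. For $p=2$ the map $\la\mapsto\la-2\bar\la$ is an orthogonal reflection. Together with Lemma~\ref{lem:converse}, this also proves the converse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
For $f\in\mathrm{Bim}^\pm(X,\alpha)$, normalize $h$ by $I\circ f^\sharp=I$. Then $f\mapsto(f^{-1})^\sharp$ is a homomorphism, and it is injective by Lemma~\ref{lem:poles}(1). Its image commutes with the translations $u\mapsto u+c$ and with the flip $u\mapsto u-2I(u)$. The translations and the flip generate a copy of $\mathrm{Isom}(\R)$ that acts faithfully on the values of $I$, so it meets this image trivially. Now apply Theorem~\ref{thm:main}.
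\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torelli}]
(1) After conjugation we may assume that $f$ is bimeromorphic. The negative parts vanish, so $dd^ch=\pi^*\te-\pi'^*\eta$ on $Z$. On a fiber of $\pi'$ the smooth function $h$ is psh, hence constant. So $\pi^*\te$ vanishes along this connected fiber, and $\pi$ is constant on it. Thus $f$ is holomorphic, and by symmetry so is $f^{-1}$. Now $dd^ch=f^*\te-\eta$ on $Y$, so $h$ is smooth and $f^*\alpha=\beta$. For the last assertion, an isometry between spaces of smooth potentials extends to their completions.

(2) Let $\pi:Z\to X$ be a modification, and write $K_Z=\pi^*K_X+E$ with $E$ effective and exceptional. Every closed positive current $T\in c_1(K_Z)$ equals $\pi^*\pi_*T+[E]$, because the difference is an exceptional divisor with trivial class. So $\langle\pi^*c_1(K_X)\rangle=\langle c_1(K_Z)\rangle$, and every birational map is an equivalence of canonical classes. Since $c_1(K_{\bar X})=-c_1(K_X)$, the statement follows from Theorem~\ref{thm:main}, applied to a small ball.

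(3) If $\beta$ is nef, an equivalence gives $\langle\pi^*\alpha\rangle=\pi'^*\beta$, which is nef. In the conjugate case, we first replace $(Y,\beta)$ by $(\bar Y,-\beta)$. Conversely, if $\langle\pi^*\alpha\rangle$ is nef, then this class is big and nef, and $\pi$ is an equivalence from $(Z,\langle\pi^*\alpha\rangle)$ to $(X,\alpha)$.
\end{proof}

\end{document}
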